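\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Tr{\operatorname{Tr}}
\def\Str{\operatorname{Str}}
\def\supp{\operatorname{supp}}
\def\dom{\operatorname{dom}}
\def\wT{{}^{w}T}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\eps{\varepsilon}
\def\gp{\varphi}
\def\gU{\Upsilon}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\RS{\mathrm{RS}}
\def\step#1#2{\par\medskip\noindent{\it\underline{Step #1:}}\hspace*{1ex}(\textit{#2}).}

\begin{document}
\title[Analytic torsion of stratified spaces]{Heat trace asymptotics and the\\
Cheeger--M\"uller theorem for stratified spaces}
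\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the analytic torsion of the $L^2$ de Rham complex on a compact
stratified space of any depth, for iterated wedge metrics with totally
geodesic strata. The flat bundle, its Hermitian metric and the dimensions of
the strata are arbitrary, the geometry of the links may vary, and neither the
Witt condition nor a spectral gap is assumed. The Ray--Singer metric differs
from a Milnor metric by one curvature integral for each stratum, in which the
singularity enters through an explicit zeta function of the link. The heart of
the proof is the determination of the constant term in the full expansion of a
parameter-dependent heat supertrace.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the analytic torsion of a compact stratified
space. The space may have any depth, its strata may have any dimensions, and
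the coefficients lie in an arbitrary flat bundle over the regular part. Our
goal is a formula of Cheeger--M\"uller type, which expresses the torsion of the
$L^2$ de Rham complex by topological data and explicit local terms. We derive
it from the short time expansion of heat traces.

Near a stratum $Y$ such a space is a bundle of cones, and a {\em wedge metric}
looks like $g_Y+dx^2+x^2g_{L,y}$. The link $L$ is itself stratified, and its
wedge metric $g_{L,y}$ depends on $y\in Y$. This dependence makes the indicial
roots of the Laplacian and its ideal boundary condition move along $Y$. We do
not restrict it. Our one geometric assumption, made precise in
Definition~\ref{adm}, is that the strata are totally geodesic.

On closed manifolds the analytic torsion was introduced by {\sc Ray} and
{\sc Singer} \cite{RS}, and identified with the Reidemeister torsion by
{\sc Cheeger} \cite{Ch79} and {\sc M\"uller} \cite{Mu}. For general flat
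bundles {\sc Bismut} and {\sc Zhang} \cite{BZ} compared the Ray--Singer metric
with the Milnor metric of a Morse function. The discrepancy is the integral of
a closed one-form against a current of {\sc Mathai} and {\sc Quillen} \cite{MQ}.

For singular spaces the heat trace expansion came first. It is due to
{\sc Cheeger} \cite{Ch83} and to {\sc Br\"uning} and {\sc Seeley} \cite{BS} for
conic Laplacians, and to {\sc Gil} \cite{Gil} for parameter-elliptic cone
operators. In higher depth it was obtained under spectral conditions on the
links in \cite{AG} and \cite{HLV}. The problem of a Cheeger--M\"uller theorem
on stratified spaces was raised by {\sc Dar} \cite{Dar}; see \cite{MV} and
\cite{Le} for variation and gluing formulas. Isolated cones were settled by
{\sc Ludwig} \cite{Lu20} and by {\sc Hartmann} and {\sc Spreafico} \cite{HS}.
{\sc Albin, Rochon} and {\sc Sher} \cite{ARS} treated an odd dimensional edge
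in an odd dimensional space, with acyclic links and a spectral gap. For an edge
of even dimension their method leaves an uncomputed term. Wedges along a
submanifold of even codimension are considered in \cite{HV}. In higher depth we
are not aware of a published comparison formula. There {\sc Ludwig}
\cite{Lu25} has conjectured that the topological side should be built from
Morse theory and the model Witten Laplacians. Our Milnor metric follows her
proposal.

As in \cite{BZ} and \cite{Lu20} we use the Witten deformation. The difficulty
is that the coefficient we need is not the leading one, and that the heat
kernel has no simple symbolic structure when the indicial roots vary. Two
observations get around this. First, the Laplacian can be described by
quadratic forms on fixed domains. Local heat supertraces therefore depend
smoothly on the metric in the supremum norm, and scaling then produces their
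full expansion. Second, the variation of the torsion is a closed one-form on
the space of metrics and weights. Hence it suffices to compute it when only the
normal geometry varies, and in that case it is the leading term of an adiabatic
limit.

Section~\ref{basics} introduces the geometry and the model cones. The cone
$C_y$ at $y\in Y$, with a Gaussian weight, has a torsion zeta function
$\zeta_{C_y}$ that is given in \eqref{zetaC} by the spectrum of the link. It
defines a metric on the flat line bundle $\det H(C_y)$ over $Y$, whose
logarithmic derivative is a closed one-form $\theta_Y$. In Section~\ref{calc} we
expand the local supertraces and study their adiabatic limit.
Section~\ref{torsion} identifies the constant term. The outcome is an anomaly
formula for the Ray--Singer metric, and the comparison formula
\[ \log\Big(\frac{\|\cdot\|_{\RS}}{\|\cdot\|_f}\Big)^2
   =-\sum_Y\int_{\wh Y}\theta_Y\wedge\psi_Y \]
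of Theorem~\ref{main}. Here $\|\cdot\|_f$ is the Milnor metric of a Morse
function, $\wh Y$ is the stratum $Y$ with collars attached, and $\psi_Y$ is a
Mathai--Quillen current. With a single stratum this is the formula of
\cite{BZ}. For an edge $Y$ with acyclic links and a flat metric on the
determinant of the coefficient bundle, it becomes
\[ \log\Big(\frac{\|\cdot\|_{\RS}}{\|\cdot\|_{\mathrm{Reid}}}\Big)^2
   =\int_Y\zeta_{C_y}'(0)\,\mathrm{Eul}(TY), \]
which covers the even dimensional edges left open in \cite{ARS}.

We work throughout with the maximal extension of $d$. The topological side is
defined by the Morse filtration, and we do not compare its normalization with
those of \cite{Dar} or \cite{Lu25}. The condition on the strata cannot simply
be dropped, since already the second fundamental form of a smooth boundary
contributes a further term \cite{BM}.

The facts we need about Hilbert complexes and the Morse filtration are proved
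in the Appendix.

\section{Elements of wedge geometry}\label{basics}
\subsection{Admissible metrics}
Let $X$ be a compact smoothly stratified space of dimension $n$. Strata of
codimension one are allowed. We use the resolution $\wt X$, cf.
\cite[Section~2]{ALMP}, a compact manifold with corners whose interior is the
regular part of $X$. Each singular stratum $Y$ gives a boundary hypersurface
$H_Y$, which fibers over the resolution $\wt Y$ of the closure of $Y$. The fiber
is the resolution $\wt L$ of the link $L$. We fix compatible collars of the $H_Y$.

A point of a stratum $Y$ of dimension $b$ then has a neighborhood resolved by a
{\em chart} $U\times[0,\eps)\times\wt L$, with $U\subset\R^b$ a ball and
coordinates $(y,x,z)$. In a chart, the collars and fibrations of the higher
strata are those of $\wt L$. We write $C$ for the infinite cone over $L$ and
$m=n-b$ for its dimension. The components of the regular part count as strata,
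with $C$ a point.

The smooth one-forms on $\wt X$ that vanish on the fibers of all $H_Y$ are the
sections of the {\em wedge cotangent bundle} $\wT^*\wt X$. In a chart it is
spanned by $dy$, $dx$ and $x\,\wT^*\wt L$. Smoothness of metrics and
endomorphisms refers to this bundle, and $O(x^k)$ means $x^k$ times something
smooth. Let $F$ be a flat complex vector bundle over $\wt X$. In a chart it is
pulled back from $\wt L$.

\begin{definition}\label{adm}
{\em Admissible data} $(g,g^F,\gp)$ consist of a smooth metric $g$ on
$\wT\wt X$, a smooth Hermitian metric $g^F$ on $F$ and a real function
$\gp\in C^\infty(\wt X)$ such that, in every chart,
\begin{enumerate}
\item[(i)] $g=g_Y+c(y)^2(dx^2+x^2g_{L,y})+O(x)$,
\item[(ii)] $g(\partial_{y_i},\partial_{y_j})
 =g_Y(\partial_{y_i},\partial_{y_j})+O(x^2)$,
\item[(iii)] $\gp=\gp_Y+O(x^2)$,
\end{enumerate}
where $g_Y$, $c$ and $\gp_Y$ depend only on $y$.
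\end{definition}

A change of trivialization alters $\partial_{y_i}$ by a vertical vector of
length $O(x)$, so these conditions do not depend on the chart. Cut-off
functions of $(y,x)$ that are constant in $x$ near $x=0$ satisfy (iii) at all
strata, and we build partitions of unity from them. The conditions are linear
in $g$ and $\gp$. Hence admissible data form a convex set, they can be patched,
and a {\em variation} $\delta=(\dot g,\dot g^F,\dot\gp)$ can be multiplied by a
cut-off function. Admissible data induce admissible data on each $\wt Y$ and on
the links, and $g_{L,y}$ is smooth in $y\in\wt Y$.

\begin{example}
Patching the metrics $|dy|^2+dx^2+x^2g_L$ shows inductively that every $X$ has
admissible metrics. In depth one, the exact wedge metrics of \cite{ARS} are
admissible. At a smooth boundary, (ii) says that the second fundamental form
vanishes.
\end{example}

\begin{lemma}[cf.\ \cite{AG}]\label{conn}
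The Levi-Civita connection of an admissible metric extends to a smooth
connection on $\wT\wt X$, depending smoothly on parameters.
\end{lemma}
\begin{proof}
In a smooth frame the connection form $\Gamma$ becomes smooth after
multiplication by powers of the boundary defining functions. So it is enough to
look near interior points of a face $H_Y$, where we use the frame
$\partial_y,\partial_x,x^{-1}\partial_z$. By Koszul's formula,
$\Gamma(x\partial_x)$, $\Gamma(x\partial_y)$ and $\Gamma(\partial_z)$ are smooth.
At $x=0$ they agree with those of the metric frozen at $(y,0)$, which is the
product of $\R^b$ and a cone. For that metric the frame is parallel in $x$ and
$y$. Thus $\Gamma(\partial_x)$ and $\Gamma(\partial_y)$ are smooth.
\end{proof}

\subsection{The $L^2$ complex}
For $0<h\le1$ we give the $F$-valued forms on the regular part the inner
product $\int e^{-2\gp/h}a(\cdot,\cdot)$, where $a$ is the pointwise inner
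product times the Riemannian density. The differential has the domain
$\{v\in L^2\mid dv\in L^2\}$. This is a Hilbert complex \cite{BL}. Its
cohomology $H(X;F)$ does not depend on the data; for pseudomanifolds it is an
intersection cohomology of middle perversity \cite{Ch80}. Put
\[ D=h(d+d^*),\qquad \Delta=D^2,\qquad \cN(D)=\Tr(1+\Delta)^{-r/2}. \]
A Hilbert complex is {\em summable} if $\cN(D)<\infty$ for some $r$, which we
then keep fixed. In that case let $\lambda$ run through the nonzero eigenvalues
of $d^*d$ in degree $q$, and set
\[ \Theta(t)=\sum_q(-1)^q\sum_\lambda e^{-t\lambda},\qquad
   \zeta(z)=\sum_q(-1)^q\sum_\lambda\lambda^{-z}. \]
Fix $\mu\ne0$ in $\det H=\bigotimes_q(\det H^q)^{(-1)^q}$ and let $|\mu|$ be the
norm defined by harmonic forms. Our main object is
\begin{equation}\label{Phi}
 \Phi=\log|\mu|^2+\int_{h^2}^\infty\Theta(t)\,\frac{dt}{t}.
\end{equation}
By Lemma~\ref{hilb}, its derivative along a variation $\delta$ is
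\begin{equation}\label{var}
 d\Phi(\delta)=\Str\big(\alpha_\delta\,e^{-\Delta}\big),\qquad
 \alpha_\delta=a^{-1}\dot a-2\dot\gp/h.
\end{equation}
If $\gp=0$ and $\zeta$ continues regularly to $z=0$, the {\em Ray--Singer
metric} is defined by $\log\|\mu\|^2_{\RS}=\log|\mu|^2+\zeta'(0)$.

The next computation is close to those in \cite{AC} and \cite{Lu20}.

\begin{proposition}\label{cone}
Let the complex of $L$ be summable, with Betti numbers $b_q$. On $C$ take the
metric $dx^2+x^2g_L$, a metric $g^F$ independent of $x$, and $\gp=sx^2/2$ with
$s>0$. Then the complex of $C$ is summable. Its harmonic forms are the
pull-backs of the harmonic $q$-forms of $L$ with $q<m/2$, and they also
represent the $L^2$ cohomology of each truncated cone. For $s=h=1$ the zeta
function is
\begin{equation}\label{zetaC}
 \zeta_C(z)=\sum_q(-1)^q\Big\{\sum_\lambda
 \Big(2\ell_q+2\sqrt{\ell_q^2+\lambda}\Big)^{-z}
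 +b_q\sum_{j\ge0}\big(4j+4\max(1,\ell_q)\big)^{-z}\Big\},
\end{equation}
where $\ell_q=q+1-m/2$ and $\lambda$ runs through the eigenvalues on coexact
$q$-forms of $L$. If $\Theta_C$ and $|\mu|$ also refer to $s=h=1$, then
\begin{equation}\label{PhiC}
 \Phi_C=\log|\mu|^2+\kappa\log\frac hs+\int_{hs}^\infty\Theta_C(t)\frac{dt}t,
 \qquad \kappa=\sum_{q<m/2}(-1)^qb_q\Big(\frac m2-q\Big).
\end{equation}
Formula \eqref{var} remains true for the unbounded variation $\partial_s$:
\begin{equation}\label{virial}
 \partial_s\Phi_C=-\big(\kappa+\Theta_C(hs)\big)/s=-h^{-1}\Str(x^2e^{-\Delta}).
\end{equation}
\end{proposition}
\begin{proof}
Put $T=s/h$. Compactly supported forms are a core for $d_L^*$. An equation
$dv=w$ may therefore be tested against eigenforms of $L$ with coefficients in
$C_0^\infty(\R_+)$. So the complex is an orthogonal sum of maximal complexes of
ordinary differential operators, one for each harmonic or coexact eigenform $e$
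of $L$. Let $e$ have degree $q$ and eigenvalue $\lambda$, and put $\ell=\ell_q$,
$\nu=\sqrt{\ell^2+\lambda}$.

For $\lambda>0$ the summand is spanned by $e$, $dx\wedge e$, $d_Le$ and
$dx\wedge d_Le$. On forms $k(x)e$ the operator $d^*d$ belongs to
\[ \int_0^\infty\big(|k'|^2+\lambda x^{-2}|k|^2\big)x^{1-2\ell}e^{-Tx^2}dx. \]
The Laguerre functions $x^{\ell+\nu}L_j^{(\nu)}(Tx^2)$, $j\ge0$, are a basis of
eigenfunctions, with eigenvalues $2T(\ell+\nu+2j)$. In degree $q+2$, multiply
the coefficient by its weight. Then $dd^*$ belongs to the same form with
$(\ell,T)$ replaced by $(-\ell,-T)$, and its eigenvalues are
$2T(\ell+\nu+2j+2)$. The summand is exact in degree $q+1$ by Hardy's
inequality. Only $2T(\ell+\nu)$ survives in the alternating sum.

For $\lambda=0$ the summand is $d/dx$ on $L^2(x^{1-2\ell}e^{-Tx^2}dx)$. This
space contains the constants exactly when $\ell<1$. The operator $dd^*$ is a
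Friedrichs extension, with eigenvalues $4T(j+\max(1,\ell))$. This gives
summability, \eqref{zetaC} and \eqref{PhiC}. On a truncated cone the partial
inverse of $d_L$ is bounded and contracts the summands with $\lambda>0$, while
$d/dx$ is onto by Hardy's inequality.

Finally let $\langle v\rangle=(x^2v,v)/(v,v)$. A harmonic $q$-form has
$\langle v\rangle=(m/2-q)/T$. The coexact eigenforms are smooth in $T$ and their
eigenvalues are proportional to $T$. Differentiating the Rayleigh quotient
gives $\langle v\rangle-\langle dv\rangle=1/T$. Summation yields
\eqref{virial}; that $x^2e^{-\Delta}$ is of trace class is shown in the proof
of Corollary~\ref{coneexp}.
\end{proof}

We denote the cohomology in Proposition~\ref{cone} by $H(C)$. If $C$ is a point,
it is the fiber of $F$. The same separation of variables shows that the complex
of a product with a closed manifold is the tensor product complex.

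\begin{proposition}\label{summ}
The complex of $X$ is summable. Moreover, let $a$ be any measurable graded
inner product that is equivalent to a fixed one with fixed constants, and let
$\gp$ be Lipschitz. Then $\cN(D)=O\big(h^{-r}(1+\|d\gp\|_\infty)^r\big)$.
\end{proposition}
\begin{proof}
Apply the min-max principle on $\dom d/\ker d$. It shows that passing to an
equivalent inner product changes the eigenvalues by bounded factors. By
induction on $n$ the links are summable, and hence so are the products of a
torus with the cones of Proposition~\ref{cone}. Elements of $\dom D$ supported
in a chart can be viewed in such a product, with an equivalent inner product.
A partition of unity now shows that $\dom D\hookrightarrow L^2$ lies in a
Schatten class. Conjugation by $e^{-\gp/h}$ turns $D$ into the operator for
$\gp=0$ plus an operator of norm $O(\|d\gp\|_\infty)$, which gives the estimate.
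\end{proof}

\subsection{Morse functions}
A point $p\in Y$ is {\em critical} for an admissible function $f$ if
$df_Y(p)=0$.

\begin{definition}
We call $f$ a {\em Morse function} if it has finitely many critical points, and
near each of them, in some chart,
\[ f=f(p)+\tfrac12\big(-|y_-|^2+|y_+|^2+x^2\big),\qquad y_-\in\R^{k_p}. \]
The pair $(g,g^F)$ is {\em standard} for $f$ if near each critical point
$g=|dy|^2+dx^2+x^2g_L$ in this chart, with $g_L$ and $g^F$ independent of $(y,x)$.
\end{definition}

Standard pairs exist by patching. Morse functions are constructed near the
union $X_b$ of the strata of dimension at most $b$, by induction on $b$, as
functions that are locally smooth in $(y,x^2)$. Suppose this is done for
$X_{b-1}$. The fields $\partial_{y_i}$ and $x\partial_x$ of a chart are tangent
to all strata, so there are no further critical points close to $X_{b-1}$. On a
stratum $Y$ of dimension $b$, the function $f_Y$ is thus given and regular
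outside a compact set. Extend it to a Morse function on $Y$, and put
$f=f_Y+k(y)x^2/2$ near $Y$. Here $k$ is supported close to the critical points
of $f_Y$ and equals one near them.

Filter the $L^2$ complex by the forms with compact support in the sets
$\{f>c\}$. By Appendix~\ref{morse}, a critical point $p$ contributes the space
$E_p=H(C_p)$, with degrees raised by $k_p$. The long exact sequences give an
isomorphism, up to sign,
\begin{equation}\label{milnor}
 \det H(X;F)\cong\bigotimes_p\big(\det H(C_p)\big)^{(-1)^{k_p}},
\end{equation}
which does not involve $g$ or $g^F$.

\section{Parameter-dependent supertraces}\label{calc}
\subsection{Localization}
Let $W$ be a compact stratified space, or one of the products $\R^b\times C$ and
$\R^b\times Z$ with $Z$ compact. In the noncompact cases let $W_R$ be the set
where all $|y_i|\le R$ and, for the cone, $x\le R$. For compact $W$ put $W_R=W$.
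Parameters $u$ range in a closed cube.

\begin{definition}
A family $(a,\gp,\alpha)$ on $W$ is {\em tame} if
\begin{enumerate}
\item[(i)] the measurable graded inner products $a$ are uniformly equivalent to
that of a fixed product metric, and $d\gp$ is uniformly bounded,
\item[(ii)] the bundle endomorphisms $\alpha$ are supported in a fixed compact set,
\item[(iii)] $a$, $\gp$ and $\alpha$ are smooth in $u$ for the supremum norm on
$W_R$, and each $u$-derivative is bounded there by a power of $R$.
\end{enumerate}
\end{definition}

For compact $W$ put $S(\alpha)=\Str(\alpha e^{-\Delta})$, where $\Delta$ is formed
with $a$ and $s\gp$, $s\ge0$. For noncompact $W$, embed $W_{2R}$ in the product
of a torus and the suspension of $L$, both of size comparable to $R$, or in the
product of such a torus and $Z$. Extend $a$ by the product inner product and cut
off $\gp$ outside $W_R$. This gives a supertrace $S_R(\alpha)$, and the
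{\em local supertrace} is $S(\alpha)=\lim_{R\to\infty}S_R(\alpha)$.

Let $I(h,s,u)$ be smooth in $u$. We say that $I$ has {\em order} $N$ if each
$u$-derivative is $O(h^N(1+s)^K)$ for some $K$. It is {\em negligible} if it has
every order, and {\em moderate} if each $u$-derivative is bounded by a power of
$(1+s)/h$. Estimates are carried over to derivatives by the interpolation
inequality
\begin{equation}\label{interp}
 \|I\|_{C^k}^2\le c_k\|I\|_{C^0}\|I\|_{C^{2k}}.
\end{equation}

\begin{lemma}\label{local}
The limit $S(\alpha)$ exists in $C^\infty$ and is moderate. If two tame families
agree near $\supp\alpha$, their local supertraces differ by a negligible
function. If they agree on $W_R$, the difference is $O(R^{-\infty})$.
\end{lemma}
\begin{proof}
We use the method of \cite{CGT}. Suppose that two summable complexes agree on
the $\varrho$-neighborhood of $\supp\alpha$. The group $e^{itD}$ propagates with
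speed $O(h)$, see Appendix~\ref{hilbert}. Write
$e^{-\lambda^2}=k_1(\lambda)+k_2(\lambda)$, where $\hat k_1$ is supported in
$|t|\le c\varrho/h$ and $k_2=O((h/\varrho)^\infty)$ in the Schwartz space. For
small $c$ the operator $k_1(D)\alpha$ is the same for both complexes. Hence the
supertraces differ by
\begin{equation}\label{fps}
 O\big((h/\varrho)^N(\cN(D)+\cN(D'))\big)\quad\text{for every }N.
\end{equation}
Now apply Proposition~\ref{summ} and Lemma~\ref{hilb} on parameter cubes of
polynomially small side, on which the weight changes by a bounded factor. They
bound each $u$-derivative of $S_R$ by a power of $R(1+s)/h$. By \eqref{fps} and
\eqref{interp}, each derivative of $S_{R'}-S_R$, $R\le R'\le2R$, is
$O((h/R)^N(1+s)^K)$. The limit therefore exists, and the same two inequalities
give the remaining assertions.
\end{proof}

The proof shows that any other way of closing up $W_R$ with polynomial bounds
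gives the same limit. Estimate \eqref{fps} also applies to the cones of
Proposition~\ref{cone}, as long as $s$ is bounded below.

\begin{lemma}\label{decay}
Consider admissible data $(g,g^F,s\gp)$ on $X$, or a cone as in
Proposition~\ref{cone}. Let $Q$ be a compact set without critical points of
$\gp$. Then $s\|v\|\le c(\|Dv\|+\|v\|)$ for $v\in\dom D$ supported in $Q$. If
$\supp\alpha\subset Q$ and $s\ge1$, the trace norm of $\alpha e^{-\Delta}$ is
$O(s^{-N}\cN(D))$ for every $N$.
\end{lemma}
\begin{proof}
We may work in a chart where $\partial_{y_1}\gp\ge c>0$. Let $\iota$ be
contraction with $\partial_{y_1}$, and let $v_\eps$ be the convolution of $v$ in
$y_1$ with an even mollifier. Cartan's formula gives
\[ (\partial_{y_1}v_\eps,v)=(\iota v_\eps,d^*v)+(\iota\,dv_\eps,v). \]
As $\eps\to0$ the right side has a limit that is $O(h^{-1}\|Dv\|\,\|v\|)$. By
Friedrichs' lemma, twice the real part of the left side tends to
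$((2sh^{-1}\partial_{y_1}\gp-a^{-1}\partial_{y_1}a)v,v)$. This proves the first
estimate. Iteration with nested cut-off functions gives
$\|\alpha v\|=O(s^{-N}\|(1+\Delta)^{N/2}v\|)$, and the second follows.
\end{proof}

\subsection{Full expansions}
\begin{definition}
The function $I$ has a {\em full expansion} if there are $c_{jl}(s,u)$ of order
zero, $j\in\mathbb Z$, $l\ge0$, such that for every $N$ the sum
$\sum_{j\le N}\sum_lc_{jl}h^j\log^lh$ is finite and differs from $I$ by a
function of order $N$. Its {\em constant part} is the polynomial
$[I]_0=\sum_lc_{0l}\log^lh$.
\end{definition}

Fix a cut-off function $\omega(x)$, equal to $1$ for $x\le1$ and to $0$ for
$x\ge2$, and put $\omega_1=-x\omega'$.

\begin{theorem}\label{expansion}
Let a tame family come from admissible data, and let the data and $\alpha$ be
jointly smooth in the point and in $u$. Then $S(\alpha)$ has a full expansion.
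\end{theorem}
\begin{proof}
We use induction on the largest codimension $m$ of a stratum that meets
$\supp\alpha$. By Lemma~\ref{local} we may assume that $W=\R^b\times C$, that
$\alpha$ is supported in $x\le1$, and that outside a compact set the data are a
fixed product with $\gp=0$. With $\Lambda(y,x,z)=(y_0+\rho y,\rho x,z)$ consider
\begin{equation}\label{rescale}
 \big(\rho^{-2}\Lambda^*g,\;\Lambda^*g^F,\;\rho^{-1}(\Lambda^*\gp-\gp_Y(y_0))\big).
\end{equation}
In the wedge frame, the coefficients of the metric are those of $g$ evaluated
at $\Lambda(y,x,z)$. So these data are admissible, smooth and tame in
$(\rho,y_0,u)$, up to $\rho=0$. Their Laplacian with parameter $h/\rho$ is the
pull-back of $\Delta$. Choose an even $\vartheta\in C_0^\infty(\R^b)$ with integral
one, and insert
\[ 1=\omega(x/h)+\int_h^\infty\omega_1(x/\rho)\frac{d\rho}\rho,\qquad
   1=\rho^{-b}\int\vartheta\Big(\frac{y-y_0}\rho\Big)dy_0, \]
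the latter with $\rho=h$ in the first term. We obtain
\begin{equation}\label{sal}
 S(\alpha)=h^{-b}G_0(h)+\int_h^1\rho^{-b}\,G(h/\rho,\rho)\frac{d\rho}\rho.
\end{equation}
Here $G(\eta,\rho)$ is the $y_0$-integral of
$S(\vartheta\,\omega_1\Lambda^*\alpha)$ for the data \eqref{rescale}, with $\eta$
in place of $h$. The function $G_0(\rho)$ is defined likewise, with $\omega$ for
$\omega_1$ and $\eta=1$. For $m=0$ only $G_0$ occurs.

By Lemma~\ref{local}, $G_0$ is smooth on $[0,1]$, with polynomial bounds in $s$.
The support of $\omega_1$ meets only strata of codimension less than $m$. So $G$
has a full expansion in $\eta$, with $\rho$ among the parameters. We finish as in
the singular asymptotics lemma of \cite{BS}. Expand $G$ in $\rho$ to order $N$,
and expand the Taylor remainder in $\eta$ to order $N$. What is left is
$O(\rho^N\eta^N)=O(h^N)$, and it contributes a function of order $N-b-1$ to
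\eqref{sal}. Every other term is a monomial in $h^{\pm1}$ and $\log h$ times an
integral $\int_h^1t^k\log^lt\;G_1(t)\,dt$ in which $G_1$ has a full expansion.
Such integrals have full expansions.
\end{proof}

\begin{lemma}\label{integrate}
Let $I$ have a full expansion. Assume that for each $\eps>0$ we have
$I=O(h^\infty)$ uniformly for $h^{-\eps}\le s\le h^{-2}$. Then the $c_{jl}$
decrease rapidly in $s$, and $\int_0^{h^{-2}}I\,ds$ has a full expansion with
coefficients $\int_0^\infty c_{jl}\,ds$.
\end{lemma}
\begin{proof}
By \eqref{interp} the assumption extends to $u$-derivatives. Fix $N$ and
$k\ge1$, and for large $s$ let $h$ range over $[s^{-k},2s^{-k}]$. There the
partial sum of order $N$ is $O(h^Ns^K)$, with $K$ independent of $k$. Linear
independence of the functions $t^j\log^lt$ on $[1,2]$ gives
$c_{jl}=O(s^{K-k/2})$ for $j<N$. Now cut the integral at $s=h^{-\eps}$, with
$\eps$ small.
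\end{proof}

Data on $C$ are called {\em conic} if $g=c^2(dx^2+x^2g_L)$ with constant $c$,
and $g^F$ is independent of $x$.

\begin{corollary}\label{coneexp}
Take a family of conic data with $\gp=sx^2/2$, where $s>0$ is one of the
parameters. Let $\alpha$ be smooth and independent of $x$, or let $\alpha=x^2$.
Then $\Str(\alpha e^{-\Delta})$ has a full expansion. Its coefficients are the
limits, as $R\to\infty$, of those of $\Str(\omega(x/R)\alpha e^{-\Delta})$.
\end{corollary}
\begin{proof}
Write $1=\omega(x)+\int_1^\infty\omega_1(x/\rho)\,d\rho/\rho$. A dilation turns the
term with $\omega_1(x/\rho)$ into a supertrace over a fixed annulus, with $(h,s)$
replaced by $(h/\rho,s\rho)$. By \eqref{fps} and Theorem~\ref{expansion} it has a
full expansion in $h$, with polynomial bounds in $\rho$. By Lemma~\ref{decay} its
trace norm is $O(h^{-r}\rho^{-\infty})$. Apply Lemma~\ref{integrate} in the
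variable $\rho$.
\end{proof}

By \eqref{virial} and \eqref{PhiC}, both $\Theta_C(h)$ and $\Phi_C$ have full
expansions. Let $\gamma$ be Euler's constant. We define the {\em cone metric} on
$\det H(C)$ by letting $\log\|\mu\|_C^2+\kappa\gamma$ be the coefficient $c_{00}$
of $\Phi_C$ for $s=c=1$. It depends smoothly on $(g_L,g^F)$. We will see in
Theorem~\ref{constant} that
\begin{equation}\label{conemetric}
 \log\|\mu\|_C^2=\log|\mu|^2+\zeta_C'(0).
\end{equation}
If $C$ is a point, the cone metric is the one induced by $g^F$.

\subsection{The curvature form}
A Euclidean bundle of rank $b$ with a metric connection carries the Thom form
$\mathcal U$ of \cite{MQ}, with values in the orientation bundle. It is closed,
natural, and multiplicative under direct sums. It is $e^{-|v|^2}$ times a
polynomial in $\nabla v$ and the curvature, and its restriction to a fiber is
$\pi^{-b/2}e^{-|v|^2}dv$.

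Consider admissible data depending on $u\in P$, and a stratum $Y$. Over
$\wt Y\times P$ we give $\wT\wt Y$ the Levi-Civita connection of $g_Y$, extended
by $\partial_u+\frac12g_Y^{-1}\partial_ug_Y$. Each boundary hypersurface $H$ of
$\wt Y$ has an inward unit normal $\nu_H$, equal to $c^{-1}\partial_x$ in a chart.
By Definition~\ref{adm} these normals are orthogonal to each other and to
$\nabla\gp_Y$. Attach infinite collars to $\wt Y$:
\[ \wh Y=\{(y,(t_H))\mid y\in\wt Y,\ t_H\ge0,\ t_H=0\text{ unless }y\in H\}. \]
This is a piecewise smooth manifold without boundary. On $\wh Y\times P$ put
\begin{equation}\label{ups}
 \gU_Y=\Big(\nabla\gp_Y+\sum_Ht_H\nu_H\Big)^*\mathcal U.
\end{equation}
For $\gp=0$ it restricts to the Euler form $\mathrm{Eul}(TY)$ on $Y$, and the
collars supply the boundary terms of the Gauss--Bonnet formula.

By homotopy invariance the lines $\det H(C_y)$ form a flat bundle over $\wt Y$.
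For a local flat section $\mu$ let
\[ \theta_Y=d\log\|\mu\|^2_{C_y}. \]
This is a smooth closed one-form on $\wt Y\times P$, which we pull back to
$\wh Y\times P$. The {\em curvature form} is the one-form on $P$ given by
\begin{equation}\label{beta}
 \beta(\partial_u)=\sum_Y\int_{\wh Y}\iota_{\partial_u}(\theta_Y\wedge\gU_Y).
\end{equation}

\begin{lemma}\label{betalemma}
\begin{enumerate}
\item[(i)] The form $\beta$ is closed. Its value $\beta(\delta)$ is linear in the
variation and depends only on the data near $\supp\delta$. It is unchanged under
$(g,\gp)\mapsto(\rho^{-2}g,\gp/\rho)$.
\item[(ii)] Let $B$ be a closed manifold. For product data on $B\times Z$ with
fixed data on $Z$ we have $\beta=0$.
\item[(iii)] For conic data on $C$ with $\gp=sx^2/2$ we have
$\beta=d\log\|\mu\|_C^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $\theta_Y\wedge\gU_Y$ is closed and decreases rapidly in the collars,
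so $\beta$ is closed by Stokes' theorem. The rest of (i) is read off from the
definition. In (ii), multiplicativity gives $\beta=\chi(B)\beta_Z=0$.

In (iii) the tip contributes $d\log\|\mu\|_C^2$. Any other stratum is
$\R_+\times Y'$ for a stratum $Y'$ of $L$, and with collars it becomes
$\R\times\wh Y'$. The bundle, its connection and $\theta$ are pulled back from
$\wt Y'\times P$. The radial component of the section in \eqref{ups} runs
through $[0,\infty)$ once for $x\ge0$ and once in the collar at $x=0$, with
opposite orientations. The two halves cancel.
\end{proof}

\subsection{Adiabatic families}
Let $B$ be a closed manifold of dimension $b$ with a metric $g_B$ and a function
$\gp_B$. Let $Z$ be a compact stratified space, and let $F$ be pulled back from $Z$.

\begin{definition}\label{adiabatic}
Admissible data on $B\times Z$, depending on $u$ and $\rho\in(0,1]$, form an
{\em adiabatic family} if the following holds. In the coframe
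$(dy/\rho,\wT^*\wt Z)$ the metric extends smoothly to $\rho=0$, as does $g^F$.
Its horizontal block is $g_B+O(\rho^2)$, its mixed block is $O(\rho)$, and
$\gp=\gp_B/\rho+O(\rho)$. The pair $(g_B,\gp_B)$ does not depend on $u$.
\end{definition}

At $\rho=0$ we get, for each $y\in B$, a family of data on $Z$ with $\gp=0$. We
mark its objects by a superscript $y$. The following result is a local relative
of the adiabatic formula in \cite{DM}. Its proof uses the local index theorem of
\cite[Chapter~XIII]{BZ}: for the trivial line bundle on $(B,g_B,\gp_B)$, the
pointwise supertrace of $e^{-\Delta}$ converges uniformly to $\gU_B$ as $h\to0$.

\begin{proposition}\label{limit}
For an adiabatic family we have, as $\rho\to0$,
\[ [\partial_u\Phi]_0\to\int_B[\partial_u\Phi^y]_0\,\gU_B,\qquad
   \beta(\partial_u)\to\int_B\beta^y(\partial_u)\,\gU_B. \]
\end{proposition}
\begin{proof}
We first localize in $B$. Then we give every horizontal direction a scale of
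its own, which allows us to use {\sc Gilkey}'s observation \cite{Gi73} that the
Euler density vanishes on a product with a line.

\step{1}{Localization}
For $y_0\in B$ let $\rho y$ be normal coordinates at $y_0$. Subtract the constant
$\gp_B(y_0)/\rho$ from $\gp$, and cut off the data outside a coordinate ball. In
the variable $y$ they form a tame admissible family on $\R^b\times Z$, smooth up
to $\rho=0$. Choose compactly supported functions $\vartheta(y)$, smooth in
$(\rho,y_0)$, with $\rho^{-b}\int_B\vartheta\,dy_0=1$ on $B$. Put
$I(\rho,h)=S(\vartheta\alpha_{\partial_u})$. By \eqref{var} and Lemma~\ref{local},
\[ [\partial_u\Phi]_0=\rho^{-b}\int_B[I]_0\,dy_0. \]
The expansion of $I$ may be differentiated in $\rho$. So the first limit follows
if we show, for each fixed $h$, that
\begin{equation}\label{leading}
 I(\rho,h)=\rho^b\,\gU_B(y_0)\,\partial_u\Phi^{y_0}+o(\rho^b),
\end{equation}
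where $\gU_B(y_0)$ is the density of $\gU_B$. For the product of
$(\rho^{-2}g_B,\gp_B/\rho)$ with the data on $Z$ belonging to $y_0$, the
supertrace factorizes and \eqref{leading} is the local index theorem.

\step{2}{Separation of the scales}
Put $\sigma_0=\sqrt\rho$, $w=\sigma_0y$ and $\xi=d\gp_B(y_0)$. Write
\[ g'=g-|dy|^2,\qquad \gp'=\gp-\xi\cdot y \]
and $g^F$ in the variable $w$. By Definition~\ref{adiabatic}, and because the
coordinates are normal, all three are smooth in $\sigma_0$ up to $\sigma_0=0$.
There $g'$ is the metric of $Z$ at $y_0$ plus the quadratic Taylor term of $g_B$,
and $\gp'$ is the quadratic Taylor term of $\gp_B$. By a cut-off in
$1\le|w|\le2$ we make them equal to the data on $Z$ at $y_0$ for $|w|\ge2$.

Now let $\sigma_1,\dots,\sigma_b$ be independent small parameters, and let $w$
denote the map $y\mapsto(\sigma_1y_1,\dots,\sigma_by_b)$. The family
\[ \big(|dy|^2+w^*g',\;w^*g^F,\;\xi\cdot y+w^*\gp'\big) \]
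is tame. Let $J(\sigma_0,\dots,\sigma_b)$ be its local supertrace of
$\vartheta\alpha_{\partial_u}$. By Lemma~\ref{local}, $J$ is smooth and
$I=J(\sqrt\rho,\dots,\sqrt\rho)+O(\rho^\infty)$. The restriction of $J$ to
$\sigma_0=0$ is the same as for the product family. Hence \eqref{leading} follows
once we know that $J$ is divisible by $\sigma_1^2\cdots\sigma_b^2$.

\step{3}{Vanishing to second order}
Fix $i\ge1$. We show that $J=\partial_{\sigma_i}J=0$ at $\sigma_i=0$, where the
data split off the $y_i$-axis. In forming $S_R$ we close up this axis to a
circle as follows. We conjugate away the weight $e^{-2\xi_iy_i/h}$. In the
coefficients we replace $y_i$ by a periodic function $\tilde y$ with bounded
derivatives, equal to $y_i$ for $|y_i|\le R$.

Let $\mathsf e=dy_i\wedge$, with adjoint $\mathsf i$. At $\sigma_i=0$ we have
$hd=\mathsf e\,\partial+d'$, where $\partial=h\partial_{y_i}+\xi_i$ is a normal
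operator and $d'$ acts in the other variables. Every operator can be written as
\[ P_0+\mathsf eP_1+\mathsf iP_2+\mathsf{e\,i}P_3 \]
with $P_j$ supercommuting with $\mathsf e$ and $\mathsf i$. Its supertrace
depends only on $P_3$. Both $\Delta$ and $\alpha_{\partial_u}$ are of the type
$P_0$, so $J=0$.

The term $dy_i^2$ occurs in $w^*g'$ only with the factor $\sigma_i^2$. Therefore
\[ \alpha_{\partial_{\sigma_i}}=\tilde yP_0+\mathsf eP_1+\mathsf iP_2 \]
at $\sigma_i=0$, for all $u$, with endomorphisms $P_j$ independent of $y_i$. In
particular, the $\sigma_i$-derivative of $\alpha_{\partial_u}$ has no
$\mathsf{e\,i}$-component. By Lemma~\ref{hilb}, the derivative of $\Delta$ is the
double supercommutator $h^2[d,[d^*,\alpha_{\partial_{\sigma_i}}]]$. Since
$\partial$ and $\partial^*$ commute with $d'$, $d'^*$ and the $P_j$, its
$\mathsf{e\,i}$-component is
\[ [\partial,[\partial^*,\tilde y]]\,P_0=-h^2\tilde y''P_0. \]
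This operator is supported in $|y_i|\ge R$, and its norm is bounded by a power of
$R$. By Duhamel's formula and finite propagation it contributes
$O(R^{-\infty})$. Letting $R\to\infty$ gives $\partial_{\sigma_i}J=0$.

\step{4}{The curvature form}
On each stratum $B\times Y$ the induced metrics again have the form of
Definition~\ref{adiabatic}. Apply Lemma~\ref{conn} to the rescaled family of
Step~1, which is a product with $\R^b$ at $\rho=0$. It shows that the connection
form is smooth in $\rho$ and that $\Gamma(\partial_{y_j})=O(\rho)$. So $\Gamma$ is
also smooth in $\rho$ on the vector fields $\rho^{-1}\partial_{y_j}$ of $B$. For a
vector field $V$ on $Y$,
\[ 2g(\nabla_{\partial_{y_j}}\partial_{y_i},V)
 =\partial_{y_j}g(\partial_{y_i},V)+\partial_{y_i}g(\partial_{y_j},V)
 -Vg(\partial_{y_i},\partial_{y_j})=O(\rho^2). \]
The horizontal Christoffel symbols are those of $\rho^{-2}g_B$ up to $O(\rho^2)$.
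Thus the limit connection is the direct sum of the Levi-Civita connection of
$g_B$ and a vertical connection. On each fiber, the latter restricts to the
connection of the data on $Z$. Moreover, $\nabla\gp$ tends to $\nabla\gp_B$, the
$\nu_H$ become vertical, and $\theta_Y$ is smooth in $\rho$. So $\gU_{B\times Y}$
tends to the product of $\gU_B$ and a vertical Thom form. As $\gU_B$ has top
degree on $B$, the second limit follows.
\end{proof}

\section{Torsion asymptotics}\label{torsion}
\subsection{The constant term}
\begin{theorem}\label{constant}
For every family of admissible data on $X$,
\[ [d\Phi]_0=\beta. \]
For every cone, $\zeta_C$ is meromorphic and regular at $0$, with
$\zeta_C(0)=-\kappa$. Formula \eqref{conemetric} holds, and for all $s,c>0$,
\begin{equation}\label{constC}
 [\Phi_C]_0=\log\|\mu\|_C^2+\kappa\,(2\log h+\gamma).
\end{equation}
\end{theorem}
\begin{proof}
Consider the defect $\cD=[d\Phi]_0-\beta$, a closed one-form with values in the
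polynomials in $\log h$. By Lemmas~\ref{local} and~\ref{betalemma},
$\cD(\delta)$ is linear in $\delta$ and depends only on the data near
$\supp\delta$. We prove by induction on $m$ that, on any space, $\cD(\delta)=0$
if $\supp\delta$ meets only strata of codimension at most $m$.

We may assume that $\delta$ is supported in a small chart at a stratum of
codimension $m$. Let $B$ be a torus of dimension $b$ and $Z$ the suspension of
the link. By patching, we can transplant the data and $\delta$ to $B\times Z$,
symmetrically at both tips. So it is enough to prove that $\cD$ vanishes on
families of data on $B\times Z$ that are invariant under the reflection of $Z$.
By the induction hypothesis, $\cD(\delta)$ is a sum of two terms, each depending
only on the germs of the data and of $\delta$ along one stratum
$Y=B\times\{\text{tip}\}$. For $m=0$ we take $Z$ to be a point and $Y=B$.

\step{1}{Reduction to conic data}
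Call a variation {\em vertical} if it does not change $(g_Y,\gp_Y)$. We denote
this pair by $(g_B,\gp_B)$. Let $\delta=\partial_u$ be vertical and supported near
$Y$. Pull back $(\rho^{-2}g,g^F,\gp/\rho)$ by the dilation $x\mapsto\rho x$. With a
fixed cut-off function of $x$, patch the result to the product of
$(\rho^{-2}g_B,\gp_B/\rho)$ and fixed metrics on $Z$.

Near $Y$ the new metric has the coefficients of $g$ at $(y,\rho x,z)$. So the
conditions of Definition~\ref{adm} make this an adiabatic family. Scaling the
data has the same effect on $d\Phi$ as replacing $h$ by $\rho h$, and it does not
change $\beta$. The defect of the new family is therefore the polynomial
$\cD(\delta)$ evaluated at $\log h+\log\rho$. By Proposition~\ref{limit} it has a
finite limit as $\rho\to0$. Hence the polynomial is constant, and
\begin{equation}\label{defect}
 \cD(\delta)=\int_B\cD^y\,\gU_B.
\end{equation}
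Here $\cD^y$ is the defect at the tip for the family of conic data
$c(y)^2(dx^2+x^2g_{L,y})$, $g^F|_{x=0}$, with $\gp=0$.

\step{2}{The cone}
We claim that $\cD^y=0$. For $m=0$ this is clear, because then
$\Phi^y=\log\|\mu\|^2_{C_y}$. Let $m>0$, and consider conic data on $C$ with
$\gp=sx^2/2$. By Corollary~\ref{coneexp} and the induction hypothesis,
$[d\Phi_C]_0-\beta$ is the defect at the tip. By \eqref{defect} with $b=0$, it
equals the defect of the same conic data with $\gp=0$.

Apply this first to the variation $\partial_s$, which does not change the conic
data. Its defect is zero, and $\beta(\partial_s)=0$ by
Lemma~\ref{betalemma}(iii). So \eqref{virial} gives $[\Theta_C(h)]_0=-\kappa$. By
the Mellin transform, $\zeta_C$ is meromorphic and regular at $0$, with
$\zeta_C(0)=-\kappa$, and
\[ \Big[\int_{hs}^\infty\Theta_C(t)\frac{dt}t\Big]_0
 =\zeta_C'(0)+\kappa\,(\log(hs)+\gamma). \]
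Together with \eqref{PhiC} this proves \eqref{conemetric} and \eqref{constC}; a
dilation reduces general $c$ to $c=1$. Since $\kappa$ is topological,
\eqref{constC} and Lemma~\ref{betalemma}(iii) now give $[d\Phi_C]_0=\beta$ for
all variations of conic data. This proves the claim. By \eqref{defect}, $\cD$
vanishes on vertical variations.

\step{3}{Product data}
Let $(g_B,\gp_B)$ vary, and take the product with fixed data on $Z$. Then
$\beta=0$ and $d\Phi=\chi(Z)\,d\Phi_B$. Here $\chi(Z)$ is the Euler characteristic
of the $L^2$ complex, and $\Phi_B$ refers to the trivial line bundle.

On $B$, formula \eqref{sal} reads $S(\alpha)=h^{-b}G_0(h)$, and the family
\eqref{rescale} extends smoothly to $\rho<0$. The map $y\mapsto-y$ shows that
$G_0$ is invariant under $(\rho,\gp)\mapsto(-\rho,-\gp)$. So the coefficient of
$h^j$ in $S(\alpha)$ has parity $(-1)^{b+j}$ in $\gp$. On the other hand, the
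Hodge star exchanges $\gp$ and $-\gp$, multiplies supertraces by $(-1)^b$, and
changes the sign of $a^{-1}\dot a$. Thus the coefficient of $h^0$ in
$S(a^{-1}\dot a)$ and the coefficient of $h^1$ in $S(\dot\gp)$ both vanish. Hence
$[d\Phi_B]_0=0$, and $\cD=0$ for product data.

\step{4}{General variations}
Given symmetric data on $B\times Z$ depending on $u$, join them linearly, with a
parameter $v\in[0,1]$, to the product data with the same $(g_B,\gp_B)$. The
variation $\partial_v$ is vertical. Since $\cD$ is closed,
\[ \partial_v\cD(\partial_u)=\partial_u\cD(\partial_v)=0. \]
By Step~3, $\cD(\partial_u)=0$ at $v=1$, and therefore also at $v=0$.
\end{proof}

\subsection{Approximation by the model operators}
Let $f$ be a Morse function. The {\em Milnor metric} $\|\cdot\|_f$ on
$\det H(X;F)$ is the metric induced by the cone metrics through \eqref{milnor}.
Write $\mu=\bigotimes_p\mu_p^{(-1)^{k_p}}$. In this subsection $(g,g^F)$ is
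standard for $f$, $\gp=sf$, and $T=s/h$.

The data near $p$ extend to a model on $\R^b\times C_p$. Its complex is the tensor
product of $b$ harmonic oscillators and the complex of Proposition~\ref{cone}.
Its harmonic forms are
\begin{equation}\label{ground}
 (T/\pi)^{k_p/2}e^{-T|y_-|^2}dy_-\wedge e,\qquad e\in H(C_p),
\end{equation}
so its cohomology is $E_p$. Its functional \eqref{Phi} is
\[ \Phi_p=(-1)^{k_p}\Big\{\Phi_{C_p}
   +\chi(C_p)\big((b-2k_p)\Phi_\R-2Tf(p)\big)\Big\}, \]
where $\chi(C_p)$ is the Euler characteristic of $H(C_p)$ and
\[ \Phi_\R=\frac12\log\frac\pi T+\int_{hs}^\infty\frac{dt}{t(e^{2t}-1)}. \]
The oscillator has the zeta function $\sum_{j\ge1}(2j)^{-z}$, with value
$-\frac12$ and derivative $-\frac12\log\pi$ at $0$. Hence
$[\Phi_\R]_0=\frac12(2\log h+\gamma)$, and \eqref{constC} gives
\begin{equation}\label{models}
 \sum_p[\Phi_p]_0=\log\|\mu\|_f^2+c_1(2\log h+\gamma),
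\end{equation}
with a constant $c_1$ that does not depend on $s$.

\begin{lemma}\label{witten}
\begin{enumerate}
\item[(i)] For each $\eps>0$ we have $\partial_s(\Phi-\sum_p\Phi_p)=O(h^\infty)$,
uniformly for $h^{-\eps}\le s\le h^{-2}$.
\item[(ii)] There is an integer $c_2$ such that
$\Phi-\sum_p\Phi_p=c_2(2\log h+\gamma)+O(h^\infty)$ for $s=h^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{var} and \eqref{virial}, each derivative in (i) is
$-2h^{-1}\Str(fe^{-\Delta})$ on the corresponding space. Near the critical points
the contributions agree by \eqref{fps}. Elsewhere they are $O(h^\infty)$. On $X$
this is Lemma~\ref{decay}. On the models it follows from Mehler's formula and the
decomposition into annuli used for Corollary~\ref{coneexp}.

For (ii), choose cut-off functions with $\sum\omega_j^2=1$, one near each critical
point and one supported away from them. Then
$\|Dv\|^2=\sum\|D\omega_jv\|^2+O(h^2\|v\|^2)$. The nonzero eigenvalues of the
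models are at least $chs=c/h$. With Lemma~\ref{decay} and the min-max principle,
we see that $\Delta$ has at most $\dim E$ eigenvalues below $c/(2h)$, where
$E=\bigoplus E_p$. Cutting off the forms \eqref{ground} shows that there are
exactly $\dim E$ of them, and that they are $O(e^{-cT})$. Let $\Pi$ be the
projection onto their eigenforms.

By Proposition~\ref{summ} the other eigenvalues contribute $O(h^\infty)$ to
$\Phi$. A small eigenvalue $\lambda$ of $d^*d$ contributes
\[ \int_{h^2}^\infty e^{-t\lambda}\frac{dt}t
   =-\log\lambda-(2\log h+\gamma)+O(h^\infty). \]
The number of such $\lambda$ in each degree is determined by the dimensions of
$E^q$ and $H^q(X;F)$. Moreover, $\log|\mu|^2-\sum(-1)^q\log\lambda$ is the
logarithm of the squared norm of $\mu$ in the determinant of the finite
dimensional complex $\operatorname{im}\Pi$.

It remains to compute this norm. Give $E$ the inner product of the model forms
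\eqref{ground}. Appendix~\ref{morse} provides a differential on $E$ and a
quasi-isomorphism $J_T:E\to\dom d$ that induces \eqref{milnor}. For $e\in E_p$,
the form $J_Te$ is a cut-off of \eqref{ground} plus a form supported in
$\{f>f(p)+\eta\}$ whose unweighted norm is polynomial in $T$. Because of the
weight $e^{-2Tf}$, the second term is exponentially smaller than the first. So
the chain map $\Pi J_T:E\to\operatorname{im}\Pi$ is an isometry up to
$O(h^\infty)$, and it is bijective since the dimensions agree. It induces the same
map in cohomology as $J_T$. The norm of $\mu$ may therefore be computed in $\det E$,
where the logarithm of its square is $\sum_p\Phi_p+O(h^\infty)$.
\end{proof}

\subsection{The comparison formula}
For the family $\gp=sf$ define on $\wh Y$
\[ \psi_Y=-\int_0^\infty\iota_{\partial_s}\gU_Y\,ds. \]
On $Y$ this is the pull-back of the Mathai--Quillen current by $\nabla f_Y$, as in
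\cite{BZ}. For a standard pair, $\theta_Y\wedge\gU_Y$ vanishes near every critical
point. Indeed, there it is pulled back by $(s,y,x)\mapsto(sy,sx)$ from a space
whose dimension is less than its degree. Away from the critical points it has
Gaussian decay in $s$ and the $t_H$. So $\theta_Y\wedge\psi_Y$ is integrable, and
\begin{equation}\label{psibeta}
 \int_0^\infty\beta(\partial_s)\,ds=\sum_Y\int_{\wh Y}\theta_Y\wedge\psi_Y.
\end{equation}

\begin{theorem}\label{main}
Let $X$ be a compact smoothly stratified space with an admissible metric $g$.
Let $F$ be a flat bundle over $\wt X$ with a smooth Hermitian metric $g^F$.
\begin{enumerate}
\item[(i)] The function $\zeta$ extends meromorphically to $\mathbb C$ and is
regular at $0$. Thus the Ray--Singer metric is defined.
\item[(ii)] For every smooth family of such pairs $(g,g^F)$ we have
$d\log\|\mu\|^2_{\RS}=\beta$, where $\beta$ is given by \eqref{beta} with $\gp=0$.
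\item[(iii)] If $(g,g^F)$ is standard for a Morse function $f$, then
\[ \log\Big(\frac{\|\cdot\|_{\RS}}{\|\cdot\|_f}\Big)^2
   =-\sum_Y\int_{\wh Y}\theta_Y\wedge\psi_Y. \]
\end{enumerate}
Every pair is joined to a standard one by a segment, so {\rm(ii)} and {\rm(iii)}
give the Ray--Singer metric in all cases.
\end{theorem}
\begin{proof}
Let the pair be standard. Put $I=\partial_s\Phi$ for $s<1$ and
$I=\partial_s(\Phi-\sum_p\Phi_p)$ for $s\ge1$. By Theorem~\ref{expansion} and the
expansion of $\Theta_C$, the function $I$ has a full expansion. By
Theorem~\ref{constant} and \eqref{models}, $[I]_0=\beta(\partial_s)$.
Lemma~\ref{witten}(ii) gives
\[ \Phi|_{s=0}=\sum_p\Phi_p|_{s=1}-\int_0^{h^{-2}}I\,ds
   +c_2(2\log h+\gamma)+O(h^\infty). \]
By Lemma~\ref{witten}(i) we may apply Lemma~\ref{integrate}. Hence $\Phi|_{s=0}$
has a full expansion, with constant part
\begin{equation}\label{final}
 \log\|\mu\|_f^2-\int_0^\infty\beta(\partial_s)\,ds+(c_1+c_2)(2\log h+\gamma).
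\end{equation}
For an arbitrary pair, integrate $d\Phi$ along a path that starts at a standard
pair. By Theorem~\ref{constant}, $\Phi$ again has a full expansion, and its
constant part is \eqref{final} plus the integral of $\beta$ along the path.

For $\gp=0$ and $t=h^2$ we have
\[ \Gamma(z)\zeta(z)=z\int_0^\infty t^{z-1}\big(\Phi-\log|\mu|^2\big)\,dt. \]
So a full expansion of $\Phi$ makes $\zeta$ meromorphic. If the constant part is
$c_0+c(\log t+\gamma)$, then $\zeta$ is regular at $0$ and
$c_0=\log|\mu|^2+\zeta'(0)$. This proves (i) and (ii), and with \eqref{psibeta} it
proves (iii).
\end{proof}

\begin{corollary}\label{gaussbonnet}
Suppose that each bundle $\det H(C_y)$ has a flat metric $\|\cdot\|_0$. Let
$\|\cdot\|_{\mathrm{top}}$ be the metric that these induce through \eqref{milnor},
and put $\tau_Y=\log(\|\cdot\|_{C_y}/\|\cdot\|_0)^2$. Then, for every admissible
pair and with $\gp=0$,
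\[ \log\Big(\frac{\|\cdot\|_{\RS}}{\|\cdot\|_{\mathrm{top}}}\Big)^2
   =\sum_Y\int_{\wh Y}\tau_Y\,\gU_Y. \]
In particular, $\|\cdot\|_{\mathrm{top}}$ does not depend on the Morse function.
\end{corollary}
\begin{proof}
Let $\mathcal B$ be the right side, formed with an arbitrary $\gp$. Then
$\beta=d\mathcal B$ by Stokes' theorem, so we may assume that the pair is standard.
For $\gp=sf$ and $s\to\infty$ the forms $\gU_Y$ concentrate at the critical points.
A critical point $p\in Y$ contributes $(-1)^{k_p}\tau_Y(p)$. It contributes nothing
on the higher strata, by the cancellation in Lemma~\ref{betalemma}(iii). Thus
$\mathcal B$ tends to $\log(\|\cdot\|_f/\|\cdot\|_{\mathrm{top}})^2$. The assertion
follows from \eqref{psibeta} and Theorem~\ref{main}(iii).
\end{proof}

\begin{example}
If the singularities are isolated and $g^F$ is flat, all $\theta_Y$ vanish, and
$\|\cdot\|_{\RS}=\|\cdot\|_f$ for standard pairs. This is the situation of
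\cite{Lu20}.
\end{example}

\begin{example}
Let $X$ have a single singular stratum $Y$. Suppose that $g^F$ induces a flat
metric on $\det F$ and that $H(L;F)=0$. Then $\det H(C_y)=\mathbb C$ and
$\tau_Y=\zeta_{C_y}'(0)$, while $\tau=0$ on the regular part. Choose
$f=\eps f_Y+x^2/2$ near $Y$, in such a way that some sublevel set is a tube around
$Y$ without other critical points. Then \eqref{milnor} comes from a handle
decomposition of $(\wt X,\partial\wt X)$, and $\|\cdot\|_{\mathrm{top}}$ is the
Reidemeister metric of this pair \cite[\S9]{Mi}. Therefore
\[ \log\Big(\frac{\|\cdot\|_{\RS}}{\|\cdot\|_{\mathrm{Reid}}}\Big)^2
   =\int_Y\zeta_{C_y}'(0)\,\mathrm{Eul}(TY). \]
The right side vanishes if $\dim Y$ is odd, as it is in \cite{ARS}. No spectral gap
and no condition on $\dim X$ is needed.
\end{example}

\renewcommand\thesubsection{\Alph{subsection}}
\renewcommand\thetheorem{\Alph{subsection}.\arabic{theorem}}
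\section{Appendix}
\setcounter{subsection}{0}
\subsection{Families of Hilbert complexes}\label{hilbert}
In the next lemma the factor $h$ is absorbed into $d$.

\begin{lemma}\label{hilb}
On a summable Hilbert complex consider the inner products $(A_u\cdot,\cdot)$, where
$A_u$ is a norm smooth family of positive invertible graded operators over the
unit cube. Put $\alpha=A^{-1}\partial_uA$.
\begin{enumerate}
\item[(i)] The resolvent $\mathcal R=(\Delta_u-z)^{-1}$ is smooth in $u$. Its
derivative is $-\mathcal R\dot\Delta\mathcal R$, where
$\dot\Delta=[d,[d_u^*,\alpha]]$ is understood as a form on $\dom\Delta_u$.
\item[(ii)] The family $e^{-\Delta_u}$ is smooth in trace norm. Each derivative is
bounded by a polynomial in $\cN(D)$, $\sup\|A^{-1}\|$ and the suprema of finitely
many derivatives of $A$.
\item[(iii)] The function $\Phi$ is smooth, and
$\partial_u\Phi=\Str(\alpha e^{-\Delta_u})$.
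\end{enumerate}
\end{lemma}
\begin{proof}
We have $d_u^*=A^{-1}d^*A$. The operator $d_u^*d$ belongs to the form $(A\,dv,dv)$ on
the fixed domain $\dom d$. After conjugation by $A$, the operator $dd_u^*$ belongs to
the form $(A^{-1}d^*v,d^*v)$ on the fixed domain $\dom d^*$, with the inner product
$(A^{-1}\cdot,\cdot)$. Both resolvents are therefore norm smooth. Their derivatives
obey polynomial bounds, also in $z$ on a sectorial contour around $[0,\infty)$. The
Hodge decomposition gives
\[ \mathcal R=(d_u^*d-z)^{-1}+(dd_u^*-z)^{-1}+z^{-1}, \]
as well as $(d_u^*d-z)^{-1}=\mathcal R-z^{-1}dd_u^*\mathcal R$ and the analogous formula
for $dd_u^*$. Differentiate the two forms and insert these formulas. The terms
$\pm z^{-1}\mathcal Rdd_u^*\alpha\,d_u^*d\mathcal R$ cancel, and (i) results.

By the contour integral, $e^{-\Delta_u/2}$ is smooth in operator norm, with polynomial
bounds. By the min-max principle it is bounded in trace norm. The inequality
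$\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ between Schatten norms shows that its
$k$-th differences with step $\eps$ are $O(\eps^{k/2})$ in Hilbert--Schmidt norm, for
every $k$. By Marchaud's inequality it is smooth in that norm, with corresponding
bounds. Squaring gives (ii).

Up to a constant, $\Theta(t)=-\sum_q(-1)^qq\Tr e^{-t\Delta_q}$. From (i) and the
cyclicity of the trace we get
$\partial_u\Theta(t)=t\Str(\alpha\Delta e^{-t\Delta})$, as in \cite{RS}. The derivative
of $\log|\mu|^2$ is the supertrace of $\alpha$ on the harmonic forms. Integration over
$t\ge1$ proves (iii).
\end{proof}

Finite propagation holds for all the inner products used in this paper. A bounded real
Lipschitz function $k$ preserves the domains of $d$ and $d^*$, and
$e^{\lambda k}De^{-\lambda k}-D$ has norm $O(h\lambda\|dk\|_\infty)$. Hence
\[ \|e^{\lambda k}e^{itD}e^{-\lambda k}\|\le\exp\big(c\,h\lambda|t|\,\|dk\|_\infty\big). \]
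Letting $\lambda\to\infty$ shows that $e^{itD}$ moves supports by $O(h|t|)$.

\subsection{The Morse filtration}\label{morse}
Let $f$ be a Morse function. Near a critical point take the field
$-y_-\partial_{y_-}+y_+\partial_{y_+}+x\partial_x$, and near any other point a coordinate
field $\pm\partial_{y_i}$ along which $f$ increases. Patching gives a smooth field $V$ on
$\wt X$, with $Vf>0$ away from the critical points. Its flow preserves the boundary
fibrations, and hence the wedge bundle. So the flow and Cartan's homotopy operator act on
$\dom d$.

For open $O\subset X$ let $\Omega(O)$ be the complex of forms in $\dom d$ with compact
support in $O$. Suppose that $O'\subset O$ are forward invariant and that every orbit in
$O$ enters $O'$. Then the homotopy formula shows that $\Omega(O')\to\Omega(O)$ is a
quasi-isomorphism. In particular, the cohomology of $\Omega(f>c)$ changes only at
critical values.

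Let $c$ be a critical value and $\eta>0$ small. For the critical points with $f(p)=c$ put
\[ Q_p=\{|y_-|^2<2\eta,\ |y_+|^2+x^2<6\eta\},\quad
   Q_p'=\{|y_-|^2<2\eta,\ |y_+|^2\le\eta,\ x^2\le\eta\}. \]
Let $O_1=\{f>c+\eta\}\cup\bigcup Q_p$ and $O_0=O_1\setminus\bigcup Q_p'$. The preceding
remark applies to $O_1\subset\{f>c-\eta\}$ and to $\{f>c+\eta\}\subset O_0$. The quotient
$\Omega(O_1)/\Omega(O_0)$ consists of the germs along the products $Q_p'$ with compact
support in $y_-$. The Poincar\'e lemmas in $y_-$ and $y_+$ have $L^2$ bounded homotopies,
and they reduce this quotient to the truncated cones. By Proposition~\ref{cone},
\[ H\big(\Omega(f>c-\eta)/\Omega(f>c+\eta)\big)=\bigoplus_{f(p)=c}E_p. \]
The class $e\in E_p$ is represented by $\omega_+\vartheta\wedge e$. Here $\vartheta(y_-)$ is a
$k_p$-form of integral one supported in $|y_-|^2<2\eta$. The cut-off function $\omega_+$
equals one for $|y_+|^2+x^2\le5\eta$ and is supported in $|y_+|^2+x^2<6\eta$.

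We construct a differential $\partial$ on $E=\bigoplus E_p$ and a chain map
$J:E\to\dom d$ by descending induction on the critical value. The form
$d(\omega_+\vartheta\wedge e)$ is a cocycle of $\Omega(f>c+\eta)$. So it equals $Je'+dv$,
where $e'$ is a cocycle made of higher critical points and $v\in\Omega(f>c+\eta)$. Put
$\partial e=e'$ and $Je=\omega_+\vartheta\wedge e-v$. By the five lemma $J$ is a filtered
quasi-isomorphism, and the resulting isomorphism $\det H(X;F)\cong\det E$ is \eqref{milnor}.

Finally, let $\vartheta_T$ be the Gaussian form in \eqref{ground}, cut off and normalized to
have integral one. Then $\vartheta_T-\vartheta=d\vartheta_T'$, where $\vartheta_T'$ has fixed
compact support in $|y_-|^2<2\eta$ and grows polynomially in $T$. Put
$Ke=\omega_+\vartheta_T'\wedge e$ and $J_T=J+dK+K\partial$. This chain map is homotopic to $J$, and
\[ J_Te-\omega_+\vartheta_T\wedge e=-v+d\omega_+\wedge\vartheta_T'\wedge e+K\partial e. \]
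The right side is supported in $\{f>c+\eta\}$ and its norm is polynomial in $T$, as required
in Lemma~\ref{witten}.

\begin{thebibliography}{99}
\bibitem{AG} P.~Albin and J.~Gell-Redman, \emph{The index formula for families of Dirac
type operators on pseudomanifolds}, J. Differential Geom. \textbf{125} (2023).
\bibitem{ALMP} P.~Albin, \'E.~Leichtnam, R.~Mazzeo and P.~Piazza, \emph{The signature
package on Witt spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).
\bibitem{ARS} P.~Albin, F.~Rochon and D.~Sher, \emph{A Cheeger--M\"uller theorem for
manifolds with wedge singularities}, Anal. PDE \textbf{15} (2022); arXiv:1807.02178.
\bibitem{AC} J.~A. \'Alvarez L\'opez and M.~Calaza, \emph{Witten's perturbation on
strata}, Asian J. Math. \textbf{21} (2017).
\bibitem{BZ} J.-M. Bismut and W.~Zhang, \emph{An extension of a theorem by Cheeger and
M\"uller}, Ast\'erisque \textbf{205} (1992).
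\bibitem{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal.
\textbf{108} (1992).
\bibitem{BM} J.~Br\"uning and X.~Ma, \emph{An anomaly formula for Ray--Singer metrics on
manifolds with boundary}, Geom. Funct. Anal. \textbf{16} (2006).
\bibitem{BS} J.~Br\"uning and R.~Seeley, \emph{Regular singular asymptotics}, Adv. Math.
\textbf{58} (1985).
\bibitem{Ch79} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math.
\textbf{109} (1979).
\bibitem{Ch80} J.~Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds},
Proc. Sympos. Pure Math. \textbf{36} (1980).
\bibitem{Ch83} J.~Cheeger, \emph{Spectral geometry of singular Riemannian spaces},
J. Differential Geom. \textbf{18} (1983).
\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel
estimates for functions of the Laplace operator, and the geometry of complete Riemannian
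manifolds}, J. Differential Geom. \textbf{17} (1982).
\bibitem{DM} X.~Dai and R.~Melrose, \emph{Adiabatic limit, heat kernel and analytic
torsion}, Progr. Math. \textbf{297}, Birkh\"auser, 2012.
\bibitem{Dar} A.~Dar, \emph{Intersection R-torsion and analytic torsion for
pseudomanifolds}, Math. Z. \textbf{194} (1987).
\bibitem{Gil} J.~B. Gil, \emph{Full asymptotic expansion of the heat trace for
non-self-adjoint elliptic cone operators}, Math. Nachr. \textbf{250} (2003);
arXiv:math/0004161.
\bibitem{Gi73} P.~Gilkey, \emph{Curvature and the eigenvalues of the Laplacian for elliptic
complexes}, Adv. Math. \textbf{10} (1973).
\bibitem{HLV} L.~Hartmann, M.~Lesch and B.~Vertman, \emph{Resolvent trace asymptotics on
stratified spaces}, arXiv:1810.04204.
\bibitem{HS} L.~Hartmann and M.~Spreafico, \emph{Intersection torsion and analytic torsion
of spaces with conical singularities}, arXiv:2001.07801.
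\bibitem{HV} L.~Hartmann and B.~Vertman, \emph{Cheeger--M\"uller theorem for a wedge
singularity along an embedded submanifold}, arXiv:2304.09650.
\bibitem{Le} M.~Lesch, \emph{A gluing formula for the analytic torsion on singular spaces},
Anal. PDE \textbf{6} (2013).
\bibitem{Lu20} U.~Ludwig, \emph{An extension of a theorem by Cheeger and M\"uller to spaces
with isolated conical singularities}, Duke Math. J. \textbf{169} (2020).
\bibitem{Lu25} U.~Ludwig, \emph{A Morse--Bott type complex and the Bismut--Zhang torsion for
intersection cohomology}, Ann. Inst. Fourier \textbf{75} (2025), 655--722.
\bibitem{MQ} V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant
differential forms}, Topology \textbf{25} (1986).
\bibitem{MV} R.~Mazzeo and B.~Vertman, \emph{Analytic torsion on manifolds with edges},
Adv. Math. \textbf{231} (2012).
\bibitem{Mi} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966).
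\bibitem{Mu} W.~M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds},
Adv. Math. \textbf{28} (1978).
\bibitem{RS} D.~B. Ray and I.~M. Singer, \emph{R-torsion and the Laplacian on Riemannian
manifolds}, Adv. Math. \textbf{7} (1971).
\end{thebibliography}

\end{document}
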